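\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\Ext}{\operatorname{Ext}}

\begin{document}

\title[Generating families and Hilbert's tenth problem]{Generating families for Legendrian surfaces and Hilbert's tenth problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rutherford and Sullivan proved that a Legendrian surface with a tame at infinity generating family has a $0$-graded augmentation to $\Z/2$, and asked whether the converse holds. We show that it does not, and that no computable condition can repair it. To each integer polynomial $P$ we associate a Legendrian sphere in $J^1\R^2$ that has a tame at infinity generating family if and only if $P$ has an integer root. Its simplicial DGA has an augmentation to every commutative ring in which $P$ has a root. Hence the existence of generating families is undecidable, even for spheres with augmentations to every field. In the positive direction, a connected Legendrian surface in $J^1\R^2$ without Reeb chords of negative degree has a fiberwise tame generating family exactly when it supports a microlocal rank one sheaf over $\Z$.
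\end{abstract}

\maketitle

{\small \tableofcontents}

\section{Introduction}

Two structures account for many of the known invariants of a Legendrian $L$ in a $1$-jet space $J^1M$. One is a generating family, which presents the front of $L$ as the critical values of a family of functions. The other is an augmentation of the Legendrian contact homology (LCH) DGA \cite{Ch,EES}. A given Legendrian may have neither, and it is natural to ask how the two existence problems compare.

For Legendrian knots in $J^1\R$ they are the same problem. A $0$-graded augmentation to $\Z/2$ exists if and only if the front has a graded normal ruling \cite{Fu,FI,Sa}. The same holds for augmentations to any field \cite{Le} and for linear at infinity generating families \cite{ChP,FR}. In particular, a finite search decides whether such a generating family exists.

For surfaces, Rutherford and Sullivan \cite[Theorem 1.1]{RS2} characterized augmentations to $\Z/2$ by chain homotopy diagrams and by Morse complex $2$-families (MC2Fs). They deduced that a tame at infinity generating family produces a $0$-graded augmentation. They asked whether this implication can be reversed, and whether every $0$-graded MC2F comes from a generating family. Later they defined a simplicial DGA over $\Z$, which computes the LCH DGA mod $2$, and constructed sheaves from its augmentations \cite{RS3}.

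Recently Courte and Shende \cite{CS} classified generating families in terms of sheaves of spectra and null-homotopies of the stable Gauss map. This moves the existence problem to sheaves of spectra, but does not say whether an augmentation to $\Z/2$ suffices. The stable Gauss map is the classical obstruction to generating families \cite{Gi,La}. It vanishes for every Legendrian sphere in $J^1\R^2$, since $\pi_2(U/O)$ is detected by $w_2$.

\subsection{Overview of results}

Our main result is that the existence problem for generating families of surfaces contains all Diophantine problems.

\begin{theorem}\label{thm:main}
There is an algorithm that assigns to each $P\in\Z[x_1,\dots,x_n]$ a Legendrian sphere $L_P\subset J^1\R^2$, with generic front and no swallowtail points, for which the following conditions are equivalent:
\begin{enumerate}
\item $P$ has a root in $\Z^n$.
\item $L_P$ has a linear at infinity generating family.
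\item $L_P$ has a tame at infinity generating family.
\item The simplicial DGA of $L_P$ has a $0$-graded augmentation to $\Z$.
\end{enumerate}
Moreover, if $P$ has a root in a commutative ring $R$, then the simplicial DGA of $L_P$ has a $0$-graded augmentation to $R$. In particular, if $P$ has a root mod $2$, then the LCH DGA of $L_P$ has a $0$-graded augmentation to $\Z/2$.

The same holds when $L_P$ is placed above a disk in any surface $M$.
\end{theorem}

\begin{corollary}\label{cor:main}
\begin{enumerate}
\item There is a Legendrian sphere in $J^1\R^2$ that has a $0$-graded augmentation to $\Z/2$, and hence a $0$-graded MC2F, but no tame at infinity generating family. Its simplicial DGA has $0$-graded augmentations to every field and to every $\Z/m$, $m\geq2$.
\item No algorithm decides, from the front of a Legendrian sphere in $J^1\R^2$, whether it has a tame at infinity generating family. This remains true for spheres having all of the augmentations in (1).
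\end{enumerate}
\end{corollary}

Thus both questions from \cite{RS2} have negative answers, and $2$ is the first dimension in which the problem is undecidable. By contrast, the existence of an augmentation to $\Z/2$ is a finite check.

The spheres are built from graphs that we call \emph{circuits}. The edges of a circuit record entries of a Morse differential, and the identity $d^2=0$ imposes equations on them. Encoding arithmetic by local pieces goes back to von Staudt and Mn\"ev \cite{Mn}; see \cite{Mc} for undecidability of a different kind in symplectic topology. The difficulty here is that our basic pieces impose equations only up to sign. Every mod $2$ solution of such equations lifts to an integer solution with values in $\{0,\pm1\}$. We overcome this with a circuit, modelled on the $2$-skeleton of the lens space $L(3,1)$, that forces an entry to be divisible by $3$. It was suggested by the realization of $3$-manifolds as Lagrangian fillings in \cite{EGL}, although we do not use that result.

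Theorem \ref{thm:main} points to $\Z$ as the coefficient ring for a corrected converse. With sheaves in place of augmentations, we prove one under a hypothesis on degrees. Reeb chords are graded as in LCH, so the chord of the standard Legendrian $2$-sphere has degree $2$.

\begin{theorem}\label{thm:converse}
Let $L\subset J^1\R^2$ be a closed connected Legendrian surface with Maslov number $0$ whose Reeb chords are non-degenerate and have degree $\geq0$. Then $L$ has a generating family that is fiberwise tame in the sense of \cite{CS} if and only if $L$ is the singular support of a compactly supported complex of sheaves of $\Z$-modules of microlocal rank one.
\end{theorem}

The closest earlier statement is the second main theorem of \cite{CS}, which lifts sheaves from $\Z$ to the sphere spectrum when all chords have degree $\leq1$. A surface in $J^1\R^2$ with a sheaf as above always has a chord of degree $2$, so that result does not apply here. Theorem \ref{thm:converse} relies on \cite{CS} and \cite{Li}. Theorem \ref{thm:main} uses neither.

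We leave two questions open.
\begin{itemize}
\item[(i)] We have not determined whether the hypothesis on degrees in Theorem \ref{thm:converse} can be dropped.
\item[(ii)] Fiberwise tameness is a weaker condition at infinity than linearity. We have not shown that the families in Theorem \ref{thm:converse} can be made linear at infinity.
\end{itemize}

\subsection{Organization}

The proof of Theorem \ref{thm:main} follows the cycle
\[
\mbox{Root}\rightarrow\mbox{Solution}\rightarrow
\left\{\begin{array}{c}\mbox{Generating family}\\ \mbox{Augmentation}\end{array}\right\}
\rightarrow\mbox{Weak solution}\rightarrow\mbox{Root}.
\]
Section \ref{sec:background} contains background. Section \ref{sec:circuits} defines circuits, their solutions, and their Legendrians. The second arrow is established in Section \ref{sec:existence} and the third in Section \ref{sec:obstruction}. Section \ref{sec:arithmetic} constructs a circuit from a polynomial and completes the proof. Theorem \ref{thm:converse} is proved in Section \ref{sec:converse}. Section \ref{sec:examples} gives examples and proves Corollary \ref{cor:main}.

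\section{Background}\label{sec:background}

Except in Section \ref{sec:converse}, $L\subset J^1M$ is a closed Legendrian surface with generic front, no swallowtail points, and a $\Z$-valued Maslov potential $\mu$. We refer to the $z$-coordinate as {\bf height}.

\subsection{Generating families}

We use the definitions of \cite[Section 2]{RS2}. A generating family $F:E\to\R$ has restrictions $f_x$ to the fibers of $E\to M$. It is {\bf linear} (resp. {\bf quadratic}) {\bf at infinity} if $E=E'\times\R^k$, where $E'$ has closed fibers, and outside a compact set $F$ is a fixed non-zero linear form (resp. non-degenerate quadratic form) on $\R^k$. In either case $F$ is {\bf tame at infinity}.

\subsection{Augmentations}\label{sec:aug}

Triangulate $M$ so that the $1$-skeleton contains the projections of the cusp edges and crossing arcs. For an open simplex $\sigma$, let $V(\sigma)$ be the free $R$-module on the non-cusp sheets above $\sigma$, graded by $\mu$. A linear map is {\bf lowering} if it takes each sheet to a combination of strictly lower sheets. If $\sigma'$ is a face of $\sigma$, then $V(\sigma)=V(\sigma')\oplus V_{\mathit{cusp}}$, where $V_{\mathit{cusp}}$ is spanned by the pairs of sheets that meet at cusps above $\sigma'$.

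After transposing matrices, a $0$-graded augmentation to $R$ of the simplicial DGA of \cite{RS3} is the same as a {\bf chain homotopy diagram} (CHD). This consists of:
\begin{enumerate}
\item For each vertex, a lowering differential of degree $-1$. It is extended over $V_{\mathit{cusp}}$ by sending the upper sheet of each pair to the lower one.
\item For each edge, a degree $0$ chain map between the differentials of its endpoints, equal to the identity plus a lowering map. It is extended over $V_{\mathit{cusp}}$ by the identity.
\item For each triangle, a lowering chain homotopy between the map of one edge and the composite of the other two.
\end{enumerate}
Mod $2$, the simplicial DGA is stable tame isomorphic to the LCH DGA; see \cite{RS1} and \cite[Section 2.3]{RS3}.

\subsection{Window systems}

The following structure lets us treat generating families and augmentations together. A {\bf window} is a triple $(x;a,b)$ with $a<b$ such that $(x,a)$ and $(x,b)$ are not on the front. It contains the points of $L$ above $x$ with height in $(a,b)$.

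\begin{definition}
Let $R$ be $\Z$ or a field. A {\bf window system} over $R$ is a local system of graded $R$-modules $H(x;a,b)$ on the space of windows, with locally constant long exact sequences
\[
\cdots\to H(x;a,b)\to H(x;a,c)\to H(x;b,c)\xrightarrow{\ \partial\ }H(x;a,b)\to\cdots,
\]
subject to two conditions.
\begin{enumerate}
\item[(W1)] If a window contains no cusp points, then there is a lowering differential of degree $-1$ on the span of its sheets whose filtration by height computes these modules and sequences for all sub-windows.
\item[(W2)] Suppose a window contains only two sheets $S,S'$, which cross above $x$. Then $H(x;a,b)\cong R^2$ is the direct sum of the image of the homology of $S$, from the side where $S$ is lower, and that of $S'$, from the side where $S'$ is lower.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:window}
Let $L$ be connected. A tame at infinity generating family gives a window system over $\Z$. A CHD over $R$ gives a window system over $R$.
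\end{proposition}

\begin{proof}
For a generating family, take $H_*(\{f_x\leq b\},\{f_x\leq a\})$, with degrees shifted so that the Morse index agrees with $\mu$. By tameness these pairs form a locally trivial family. The Morse complex gives (W1). In (W2), a basis is given by the descending disks of the two critical points, and these vary continuously with $x$.

For a CHD and $x\in\sigma$, take the homology of the subquotient of $V(\sigma)$ spanned by the sheets in the window, using the differential of any vertex of $\sigma$. The edge maps identify the results for different vertices, and the homotopies make these identifications consistent. Near a face of $\sigma$, each cusp pair spans an acyclic summand lying entirely inside or entirely outside the window. We therefore obtain a local system, and (W1) holds by construction. Above a crossing arc no lowering map has an entry between the crossing sheets, which gives (W2).
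\end{proof}

\section{Circuits and their Legendrians}\label{sec:circuits}

\subsection{Circuits}

\begin{definition}
A {\bf circuit} is a finite directed graph $\Gamma$, without multiple edges, with the following data.
\begin{enumerate}
\item Each vertex $i$ has a {\bf level} $\mu(i)\in\{0,1,2\}$ and a {\bf rank} $n_i\in\{1,2\}$. Each edge $i\to j$ has $\mu(i)=\mu(j)+1$.
\item Some edges are designated as {\bf unit edges}.
\item Some pairs $(a,c)$ of vertices of levels $2$ and $0$ are designated as {\bf gates}. A {\bf middle} of $(a,c)$ is a vertex $b$ with edges $a\to b\to c$. A gate must have two or three middles, and these edges are its {\bf arms}.
\end{enumerate}
\end{definition}

A vertex $i$ of rank $2$ has two {\bf sheets}, $i^+$ and $i^-$. A vertex of rank $1$ has one sheet, also written $i$. Let $R^i$ be the free $R$-module on the sheets of $i$. For an edge $i\to j$ define $J:R^i\to R^j$ as follows.
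\[
\begin{array}{c|c|c|c|c}
(n_i,n_j)&(1,1)&(2,2)&(1,2)&(2,1)\\ \hline
J& i\mapsto j& i^\pm\mapsto j^\pm& i\mapsto j^-& i^+\mapsto j,\ \ i^-\mapsto0
\end{array}
\]
We say that a unit edge {\bf matches} a sheet $s$ with $Js$ whenever $Js\neq0$. The {\bf sheet graph} has the sheets as vertices and the matched pairs as edges. The circuit is {\bf spherical} if its sheet graph is a tree.

\begin{definition}
Consider linear maps $d_e:R^i\to R^j$, one for each edge $e=(i\to j)$.
\begin{enumerate}
\item They form a {\bf solution} if $d_e=J$ for all unit edges and
\begin{equation}\label{eq:gate}
\textstyle\sum_b d_{b\to c}\,d_{a\to b}=0
\end{equation}
for all gates $(a,c)$. The solution is {\bf complete} if \eqref{eq:gate} holds for all pairs $(a,c)$.
\item They form a {\bf weak solution} if the conditions for a solution hold after multiplying each $J$, and each term of \eqref{eq:gate}, by a unit of $R$. This unit must be $1$ when all vertices involved in that edge or term have rank $2$.
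\end{enumerate}
\end{definition}

\subsection{Drawings}

Edges $i\to j$ and $i'\to j'$ are {\bf compatible} if they have no common vertex, and $i\to j'$ and $i'\to j$ are not both edges.

\begin{definition}
A {\bf drawing} of $\Gamma$ consists of disjoint closed disks in $\R^2$, one for each gate and one {\bf test disk} for each unit edge, together with an embedded tree $T_e$ for each edge $e$, called its {\bf wire}. The wire $T_e$ has one leaf on the boundary of each gate disk for which $e$ is an arm, and one on the boundary of its test disk if $e$ is a unit edge. It is otherwise disjoint from the disks. We require:
\begin{enumerate}
\item[(D1)] Distinct wires meet only in transverse double points, and only if their edges are compatible.
\item[(D2)] Around a gate $(a,c)$ with two middles $b,b'$, the arm $a\to b$ is next to $b'\to c$. Around a gate with three middles, arms from $a$ alternate with arms to $c$, and $a\to b$ is opposite to $b\to c$.
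\item[(D3)] For a vertex $i$ of rank $2$, let $K_i$ be the union of the wires of the edges at $i$ and the disks of the gates involving $i$. The test disk of each unit edge at $i$ has its interior in the unbounded component of $\R^2\setminus K_i$.
\end{enumerate}
\end{definition}

Write $i\succ j$ if $i\to j$ is an edge or if $(\mu(i),\mu(j))=(2,0)$. This is a partial order. Fix a large round disk $\D$ containing the drawing.

\begin{lemma}\label{lem:heights}
There are smooth functions $z_i:\D\to\R$, one for each vertex, with the following properties.
\begin{enumerate}
\item[(Z1)] If $i\succ j$, then $z_i>z_j$.
\item[(Z2)] Near $\partial\D$ and near each test disk, the $z_i$ are distinct constants. Near $\partial\D$ they increase with level.
\item[(Z3)] On the disk of a gate $(a,c)$, no other vertices besides the middles have heights in $[z_c,z_a]$. In suitable round coordinates, the heights of the middles are affine and agree at the center. The middle $b$ is the highest one at the leaf of $a\to b$, and the lowest one at the leaf of $b\to c$.
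\item[(Z4)] Along the wire of $i\to j$, no other $z_k$ lies in $[z_j,z_i]$, except on finitely many disjoint arcs that avoid the vertices of the wire. Along each such arc, a single $z_k$ crosses $z_i$ and $z_j$ once each, transversally.
\item[(Z5)] The graphs of the $z_i$ are in general position.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a set of vertices convex if it contains every vertex lying between two of its members. Collapsing a convex set to a point gives a partial order again, so a convex set is consecutive in some linear extension of $\succ$. The vertex set of an edge or of a gate is convex. If two edges are compatible, then one remains convex after the other is collapsed. [Otherwise $i\succ j'$ and $i'\succ j$. This forces $\mu(i)=\mu(i')$, so that both relations are edges.]

At each disk, each double point, and each remaining vertex of a wire, choose a linear extension in which the relevant gate or edges are consecutive. Realize it by constant heights. On a gate disk, replace the heights of the middles by a common constant plus small linear functions with equally spaced gradients. For two middles, (D2) lets us choose coordinates in which the crossing line separates $a\to b$ and $b'\to c$ from the other two arms. For three middles, the pairs (highest, lowest) in the six sectors are
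\[
(b_1,b_3),\ (b_2,b_3),\ (b_2,b_1),\ (b_3,b_1),\ (b_3,b_2),\ (b_1,b_2).
\]
By (D2) we can arrange that these sectors contain, respectively, the arms
\[
a\to b_1,\quad b_3\to c,\quad a\to b_2,\quad b_1\to c,\quad a\to b_3,\quad b_2\to c.
\]

At the two ends of each remaining arc of $T_e$ we now have linear extensions of the partial order with $e$ collapsed. Any two linear extensions of a finite partial order are joined, through linear extensions, by transpositions of adjacent elements. Performing these one at a time along the arc gives (Z4). Since (Z1) is a convex open condition, the functions extend over $\D$ with the required boundary values. A small perturbation away from the disks and from $\partial\D$ gives (Z5).
\end{proof}

\subsection{The Legendrian of a drawing}\label{sec:leg}

Give the sheet $i$ or $i^-$ the height $z_i$, and give $i^+$ the height $z_i+\epsilon_i$. Here the $\epsilon_i>0$ are generic and sufficiently small. We call the sheets of $i$ its {\bf block}. Write $h_s$ for the height of a sheet $s$, and $\mu(s)$ for the level of its vertex.

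For each $s$, add a {\bf partner} sheet $s'$ with $\mu(s')=\mu(s)+1$ and constant height $h_{s'}=h_s(\partial\D)+A$. The constant $A$ is so large that all partners lie above all blocks. Now make two rotationally symmetric modifications.
\begin{enumerate}
\item[(a)] \emph{In the test disk of $i\to j$, moving inward.} Unless $n_i=n_j=1$, let the lowest sheet of $i$ cross the highest sheet of $j$. Matched sheets are now adjacent, and we end each matched pair at a circle of cusps. All of this takes place within the range of heights of the two blocks, which contains no other sheets by (Z2) and (Z4).
\item[(b)] \emph{In a collar outside $\D$, moving outward.} Let $s$ be the lowest remaining sheet. Its partner $s'$ is the lowest remaining partner. Let $s'$ descend across the sheets between them and meet $s$ at a circle of cusps. Repeat until no sheets remain.
\end{enumerate}

The result is the generic front of a closed embedded Legendrian $L(\Gamma)\subset J^1\R^2$ with Maslov potential $\mu$. Step (b) is a version of the doubling trick used in \cite{Gu,CS}. Without (a), each $s\cup s'$ would be a sphere, and (a) forms one connected sum for each edge of the sheet graph. Hence $L(\Gamma)$ is a sphere when $\Gamma$ is spherical.

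\section{From solutions to augmentations and generating families}\label{sec:existence}

A complete solution defines a differential $d$ on $\bigoplus_iR^i$. Let $\widehat C$ be the free module on all sheets and partners, with differential
\[
\widehat ds=ds,\qquad \widehat ds'=s-(ds)'.
\]
By (Z1) and (Z2), $\widehat d$ is lowering at every point of $\D$ outside the test disks.

\subsection{Constructing an augmentation}

\begin{proposition}\label{prop:aug}
If $\Gamma$ has a complete solution over a commutative ring $R$, then $L(\Gamma)$ has a CHD over $R$.
\end{proposition}

\begin{proof}
Assign $\widehat d$ to the part of $\D$ outside the test disks, and continue it radially through (a) and (b). At each crossing circle the entry between the crossing sheets is $0$, so the differential remains lowering.

Just before a cusp circle, we have adjacent sheets $p,q$ with $\widehat dp=q+(\mbox{lower sheets})$. Insert a circle there, across which the basis changes by
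\[
q\mapsto\widehat dp,\qquad u\mapsto u-\langle\widehat du,q\rangle\,p\quad(u\neq p,q).
\]
This is the identity plus a lowering map, and it splits off the summand $p\mapsto q$. Continue past the cusp with the complementary summand. In (a), this does not change the entry $1$ of the other matched pair. In (b), we have $\widehat ds'=s$ at the moment when $s'$ and $s$ are removed. The remaining complex is therefore the quotient by this pair, and the procedure can be repeated.

Choose a triangulation as in Section \ref{sec:aug} that is transverse to the inserted circles. Give each vertex the differential at its location. Give each edge the ordered product of the basis changes, or their inverses, at the circles it crosses. The circles are disjoint from one another and from the singular set, so the product around each triangle is the identity. We may thus take all homotopies to be $0$.
\end{proof}

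\subsection{Constructing a generating family}

\begin{proposition}\label{prop:gf}
If $\Gamma$ has a complete solution over $\Z$, then $L(\Gamma)$ has a linear at infinity generating family.
\end{proposition}

\begin{proof}
The fiber will be $N=S^{10}\times\R$, with projection $\tau:N\to\R$. All functions below equal $\tau$, and all gradient-like vector fields equal $\partial_\tau$, outside a compact set.

\medskip
\noindent{\bf Step 1:} Realizing $\widehat C$.

Starting from $\tau$, create a cancelling pair of critical points of indices $\mu(s)+4$ and $\mu(s)+5$ for each $s$. Order the critical values by index. The Morse complex is isomorphic to $\widehat C$, because the elements $s'$ and $\widehat ds'$ form a basis of $\widehat C$.

All indices lie between $4$ and $7$. By the basis theorem \cite[Theorem 7.6]{Mi}, any basis in each degree can be represented by the descending disks. We choose the basis of sheets. The level sets between consecutive indices are simply connected, and the ascending and descending spheres in them have codimension at least $4$. The Whitney trick \cite[Theorem 6.6]{Mi} therefore removes pairs of intersections of opposite sign without creating others.

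We obtain a function $f_0$ and a Morse--Smale gradient-like field $\xi$ with the following property. If $\mu(p)=\mu(q)+1$, then exactly $|\langle\widehat dp,q\rangle|$ trajectories descend from $p$ to $q$.

\medskip
\noindent{\bf Step 2:} Defining the family above $\D$.

Let $\mathcal K$ be the convex set of functions that differ from $f_0$ by a constant near each critical point and have positive derivative along $\xi$ elsewhere. Let $\mathcal C$ be the open convex set of assignments $h$ of real numbers to the critical points such that $h(p)>h(q)$ whenever a trajectory descends from $p$ to $q$. Taking critical values is an affine map $\mathcal K\to\mathcal C$.

Two consecutive critical values can be interchanged within $\mathcal K$ if no trajectory joins the critical points \cite[Theorem 4.1]{Mi}. Following a generic path in $\mathcal C$, we see that every $h\in\mathcal C$ with distinct values is attained. Every point of $\mathcal C$ is interior to a simplex with such vertices, so the map has local affine sections. A partition of unity combines them into a smooth section $\Phi:\mathcal C\to\mathcal K$.

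The heights $h(x)$ from Section \ref{sec:leg}, before the modifications, lie in $\mathcal C$ for all $x\in\D$. [A trajectory that drops the index by $1$ comes from a non-zero entry of $\widehat d$. A trajectory that drops it by more either starts at a partner or runs from level $2$ to level $0$. In these cases use (Z2), the choice of $A$, and (Z1).] Put $f_x=\Phi(h(x))$. This family is constant near $\partial\D$ and near each test disk.

\medskip
\noindent{\bf Step 3:} Making the modifications (a) and (b).

No trajectory joins two critical points that are required to cross. In (a), this holds because their entry of $J$ is $0$. In (b), $s'$ crosses sheets of level at least $\mu(s)$, and none of them appears in $\widehat ds'$.

Each pair that is required to meet at a cusp has consecutive critical values and is joined by a single transverse trajectory. It can be cancelled by a path of functions with one generic death, supported between nearby regular levels; see \cite[Theorem 5.4]{Mi} and \cite{Lau}. All later moves involve critical points on one side of these levels, so they are unaffected.

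This gives paths of functions with the required sequences of crossings and cusps. Two generic $1$-dimensional fronts with the same sequence differ by a diffeomorphism $(\rho,z)\mapsto(\lambda(\rho),\varphi_\rho(z))$. After reparametrizing and composing with compactly supported diffeomorphisms $\varphi_\rho$, our paths therefore generate exactly the radial slices of (a) and (b). We insert them radially.

\medskip
\noindent{\bf Step 4:} Adjusting the family at infinity.

Beyond the collar the family is a constant function $f_\infty$ without critical points. Flowing up from a low level of $f_\infty$ gives a diffeomorphism $\psi$ of $N$ with $f_\infty\circ\psi=\tau$, and with $\tau\circ\psi=\tau$ outside a compact set. Then $F(x,\cdot)=f_x\circ\psi$ generates $L(\Gamma)$ and equals $\tau$ outside a compact subset of $\R^2\times N$.
\end{proof}

\section{From window systems to weak solutions}\label{sec:obstruction}

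Throughout this section, $\Gamma$ is spherical and $L(\Gamma)$ has a window system over $R$, where $R$ is $\Z$ or a field.

\subsection{The local system of a block}

The block of $i$ is {\bf clear} at $x$ if some window above $x$ contains this block and nothing else. By (W1), the homology $H_i(x)$ of that window is free of rank $n_i$ and lies in degree $\mu(i)$. If $n_i=2$, the sheet $i^-$ determines a rank one summand $\ell_i(x)\subset H_i(x)$. We will extend $H_i$ across the places where blocks cross. This is a version for blocks of the microlocal monodromy of \cite{STZ}.

A {\bf chart} is a disk $U\subset\D$ with a set $B$ of two or three vertices, subject to two conditions. First, in coordinates making $U$ round, the differences $z_b-z_{b'}$ for $b,b'\in B$ are linear and span a space of dimension $|B|-1$. Second, there is a continuous family of windows above $U$ containing exactly the blocks of $B$. We write $W$ for the homology of this family of windows.

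Gate disks, with their middles, are charts. By (Z5), every point where heights coincide is the center of a chart. The $\epsilon_i$ are taken small with respect to a finite collection of charts covering all such points.

\begin{lemma}\label{lem:split}
For a chart $(U,B)$ there is a decomposition $W=\bigoplus_{b\in B}W_b$ with the following property. Wherever the blocks of $B$ are clear, the homology of the lowest $k$ of them injects onto the sum of the corresponding $W_b$. The resulting isomorphisms $W_b\cong H_b(x)$ take a fixed submodule of $W_b$ to $\ell_b(x)$.
\end{lemma}

\begin{proof}
Every ordering of $B$ occurs in some sector of $U$. In a sector where levels do not increase with height, the differential in (W1) vanishes for degree reasons. Hence the rank of $W$ equals the number of sheets, and the differential vanishes at every point of $U$.

After subtracting one $z_b$ from all heights, the sheets of $B$ are planes. The chambers between them are convex, and each is determined by the set $A$ of sheets below it. The homology below this chamber is thus a well-defined submodule $W_A\subset W$ of rank $|A|$. If $S$ and $S'$ cross directly above $A$, then (W2) gives
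\[
W_{A\cup\{S,S'\}}=W_{A\cup\{S\}}+W_{A\cup\{S'\}}.
\]

Now suppose the blocks $b$ and $b'$ cross directly above $A$. Along a transversal, each sheet of $b$ crosses each sheet of $b'$ once. If $I\subset b$ and $I'\subset b'$ consist of some number of lowest sheets, induction on $|I|+|I'|$ gives
\begin{equation}\label{eq:sum}
W_{A\cup I\cup I'}=W_{A\cup I}+W_{A\cup I'}.
\end{equation}
In particular $W_{b\cup b'}=W_b+W_{b'}$, and for three blocks $W=W_{b\cup b'}+W_{b\cup b''}$. So the $W_b$ span $W$, and the sum is direct by a count of ranks. Taking $I=\{b^-\}$ in \eqref{eq:sum} shows that $W_{A\cup\{b^-\}}=W_A+W_{\{b^-\}}$ for every union $A$ of other blocks. This is the last assertion.
\end{proof}

Outside the test disks of its own edges, the block of $i$ is clear except in a thin neighborhood of the curves $z_i=z_k$. The case $|B|=2$ of the lemma identifies $H_i$ on the two sides of such a curve. Explicitly, this {\bf crossing isomorphism} is the inclusion $H_i\to W$ on the side where $i$ is lower, followed by the projection $W\to H_i$ on the other side. It is locally constant along the curve.

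Two of these curves meet only where three heights agree. There the case $|B|=3$ shows that the four crossing isomorphisms compose to the identity. Thus $H_i$ and $\ell_i$ extend to local systems on the complement in $\D$ of the open test disks of the unit edges at $i$.

\subsection{The map along a wire}

Where the blocks of an edge $e=(i\to j)$ are clear and adjacent, there is a connecting homomorphism $d_e:H_i\to H_j$.

\begin{lemma}\label{lem:wire}
The maps $d_e$ extend to a map of local systems along $T_e$.
\end{lemma}

\begin{proof}
We only need to consider one of the arcs in (Z4). Orient it so that $k$ starts above $i$ and ends below $j$. At a point where $k$ lies between them, let $Y$ be the homology of the window of $i$ and $k$, and $Y'$ that of $k$ and $j$. We have connecting maps $\partial:Y\to H_j$ and $\partial':H_i\to Y'$, a projection $\mathrm{pr}_i:Y\to H_i$, and an inclusion $\mathrm{in}_j:H_j\to Y'$. By (W1),
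\[
\partial'\circ\mathrm{pr}_i=\mathrm{in}_j\circ\partial .
\]
The pair $(Y,\partial)$ continues back to the start of the arc, where $d_e^{\mathrm{start}}=\partial\circ\mathrm{in}_i$. The pair $(Y',\partial')$ continues to the end, where $d_e^{\mathrm{end}}=\mathrm{pr}_j\circ\partial'$. Therefore
\[
d_e^{\mathrm{end}}\circ(\mathrm{pr}_i\circ\mathrm{in}_i)=(\mathrm{pr}_j\circ\mathrm{in}_j)\circ d_e^{\mathrm{start}},
\]
and the maps in parentheses are the crossing isomorphisms.
\end{proof}

\subsection{Constructing a weak solution}

\begin{proposition}\label{prop:weak}
If $\Gamma$ is spherical and $L(\Gamma)$ has a window system over $R$, then $\Gamma$ has a weak solution over $R$.
\end{proposition}

\begin{proof}
Suppose $n_i=2$. By (D3), $H_i$ is defined on $K_i$ and on all bounded components of its complement. It is therefore trivial on $K_i$. Choose a trivialization $H_i|_{K_i}\cong R^i$ taking $\ell_i$ to the span of $i^-$. If $n_i=1$, trivialize $H_i$ separately on each wire and each gate disk. These choices differ by units where they meet. By Lemma \ref{lem:wire}, each $d_e$ becomes a constant map $R^i\to R^j$.

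\emph{Gates.} On the disk of $(a,c)$, the connecting maps $H_a\to W\to H_c$ compose to zero. By Lemma \ref{lem:split}, $W=\bigoplus W_b$. Evaluating at the leaf where $b$ is highest shows that the $W_b$-component of the first map is $d_{a\to b}$. Evaluating at the leaf where $b$ is lowest shows that the second map restricts to $d_{b\to c}$ on $W_b$. This gives \eqref{eq:gate}, with units arising only from vertices of rank $1$.

\emph{Unit edges.} Unless $n_i=n_j=1$, the lowest sheet of $i$ crosses the highest sheet of $j$ in the test disk. By (W2), the corresponding entry of $d_e$ is $0$. The homology of the window containing both blocks is constant on the test disk, and we compute it at the center.
\begin{itemize}
\item If $n_i=n_j$, it is zero. So $d_e$ is an isomorphism, which takes $\ell_i$ onto $\ell_j$ in rank $2$.
\item If $(n_i,n_j)=(1,2)$, it is $R$ in degree $\mu(j)$. So $d_e$ is injective with free cokernel, and its image is $\ell_j$.
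\item If $(n_i,n_j)=(2,1)$, it is $R$ in degree $\mu(i)$. So $d_e$ is onto, with kernel $\ell_i$.
\end{itemize}
Thus $d_e$ is a unit multiple of $J$ unless both ranks are $2$. The unit edges with both ranks equal to $2$ form a forest. Working outward from a root in each tree, we change the trivializations by constant automorphisms preserving the $\ell_i$ so that $d_e=J$ on these edges. This does not affect the other conclusions.
\end{proof}

\section{From polynomials to circuits}\label{sec:arithmetic}

\subsection{A circuit for divisibility by $3$}\label{sec:three}

The circuit $\Gamma_3$ has the following vertices.
\begin{itemize}
\item Rank $2$: vertices $v_t$, $t\in\Z/6$, of level $2$ for even $t$ and level $1$ for odd $t$; vertices $w_t$, $t\in\Z/18$, of level $1$ for even $t$ and level $0$ for odd $t$; and a vertex $o$ of level $2$.
\item Rank $1$: vertices $p,p'$ of level $1$ and $q$ of level $0$.
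\end{itemize}
Its edges, each directed toward the lower level, are
\begin{gather*}
e_t=\{v_t,v_{t+1}\},\quad r_t=\{v_t,w_t\},\quad f_t=\{w_t,w_{t+1}\},\quad g_t=\{o,w_t\}\ \ (t\mbox{ even}),\\
\beta=\{v_0,p\},\quad\alpha=\{p,w_1\},\quad\pi=\{v_0,p'\},\quad\kappa=\{p,q\},\quad y=\{p',q\}.
\end{gather*}
Here $e_t$ depends only on $t$ mod $6$. The unit edges are
\[
e_1,\dots,e_5,\qquad r_6,\qquad f_t\mbox{ and }g_t\mbox{ for even }t,\qquad\alpha,\ \pi,\ \kappa .
\]
The gates, listed by their vertex sets, are
\[
Q_t=\{v_t,v_{t+1},w_t,w_{t+1}\},\quad C_t=\{o,w_t,w_{t+1},w_{t+2}\}\ \ (t\mbox{ even}),\quad G=\{v_0,p,p',q\},
\]
except that $Q_0$ has $p$ as a third middle. Without $p$, the squares $Q_t$ and $C_t$ tile a disk whose boundary wraps three times around the hexagon of the $v_t$.

The sheet graph consists of two trees. One contains $p'$ and the $+$ sheets, and the other contains $p$, $q$ and the $-$ sheets. Every pair $(a,c)$ that has a middle is a gate, so all solutions of $\Gamma_3$ are complete.

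\begin{proposition}\label{prop:three}
\begin{enumerate}
\item If $R$ is $\Z$ or a field, then every weak solution of $\Gamma_3$ has $d_y\in3R$.
\item For every commutative ring $R$ and every $x\in R$, there is a solution with $d_y=3x$.
\end{enumerate}
\end{proposition}

\begin{proof}
We denote each map by the name of its edge, and identify all the rank $2$ modules. Let $\nu$ be the nilpotent map $i^+\mapsto i^-\mapsto0$, and put $U=-e_0$.

The gates $C_t$ say that $f_t=-1$ for odd $t$. The gates $Q_t$, $1\leq t\leq17$, then say that
\[
r_t=r_{t+1}\quad(t\mbox{ odd}),\qquad r_t=-r_{t+1}e_t\quad(t\mbox{ even}).
\]
Starting from $r_{18}=r_0$, we find $r_{12}=r_0U$ and $r_1=r_6=r_0U^2$. So the condition $r_6=1$ means that $U$ is invertible and $r_0=U^{-2}$. The gates $G$ and $Q_0$ read
\[
\kappa\beta+y\pi=0,\qquad -U+U^{-2}+\alpha\beta=0.
\]
In a weak solution, the terms involving vertices of rank $1$ may be multiplied by units. In any case,
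\[
U^{-2}-U=\lambda\,y\,\nu\qquad\mbox{for a unit }\lambda .
\]

For (1), assume $y\neq0$. Then $U$ commutes with $\nu$, so $U=a-x\nu$ for some $a,x\in R$. The diagonal entries give $a^3=1$. Hence $U^{-2}=a+2x\nu$, and $\lambda y=3x$.

For (2), take $U=1-x\nu$, $r_0=1+2x\nu$, $\beta=-3x\pi$ and $y=3x$.
\end{proof}

\begin{proposition}\label{prop:draw}
The circuit $\Gamma_3$ has a drawing.
\end{proposition}

\begin{proof}
We describe the drawing by the word of wires met by a ray from the origin, as the ray makes one counterclockwise turn. Words are read outward, so that ``left'' means toward the origin.

Put $\mathbf e=e_0e_2e_4$ and $\mathbf e'=e_1e_3e_5$. For now these six wires are circles about the origin. The word always begins with $\mathbf e$ and ends with $\mathbf e'$. For $t=0,2,\dots,16$ in turn, the part in between changes as follows.
\[
\begin{array}{rll}
& r_t\,g_t & \\
\rightsquigarrow& e_t\,r_t\,g_t & \mbox{a branch of $e_t$ arrives from $\mathbf e$;}\\
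\rightsquigarrow& f_t\,r_{t+1}\,g_t & \mbox{$Q_t$ replaces $e_t\,r_t$ by $f_t\,r_{t+1}$;}\\
\rightsquigarrow& f_t\,r_{t+1}\,e_{t+1}\,g_t & \mbox{a branch of $e_{t+1}$ arrives from $\mathbf e'$, crossing $g_t$;}\\
\rightsquigarrow& f_t\,r_{t+2}\,f_{t+1}\,g_t & \mbox{$Q_{t+1}$ replaces $r_{t+1}\,e_{t+1}$ by $r_{t+2}\,f_{t+1}$;}\\
\rightsquigarrow& r_{t+2}\,f_t\,f_{t+1}\,g_t & \mbox{$f_t$ crosses $r_{t+2}$;}\\
\rightsquigarrow& r_{t+2}\,g_{t+2} & \mbox{$C_t$ replaces $f_t\,f_{t+1}\,g_t$ by $g_{t+2}$.}
\end{array}
\]
After nine rounds the picture closes up. At $Q_0$ add two short wires, so that this gate replaces $e_0\,\alpha\,r_0$ by $f_0\,\beta\,r_1$. Put $G$ at the end of $\beta$, with short wires $\pi,\kappa,y$ in an order allowed by (D2). Finally, in a narrow sector $\Theta$ just after $Q_0$, remove an arc from each of the six circles. All wires are now trees, and only $f_0$, $r_1$ and $g_0$ pass through $\Theta$.

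\emph{Condition} (D1). The double points are between $e_s$ and $e_{s\pm2}$, and, for even $t$, between $e_{t+1}$ and $g_t$ and between $f_t$ and $r_{t+2}$. In each case the edges are disjoint. The first pairs are compatible because opposite vertices of the hexagon are not adjacent. The second are compatible because $o$ is not adjacent to any $v_s$. The third are compatible because the two edges start at different levels.

\emph{Condition} (D2). The cyclic orders at $Q_t$, $Q_{t+1}$ and $C_t$ are
\[
(e_t,r_t,r_{t+1},f_t),\qquad(r_{t+1},e_{t+1},f_{t+1},r_{t+2}),\qquad(f_t,f_{t+1},g_t,g_{t+2}).
\]
As required, $e_s$ is next to $f_s$ at $Q_s$, and $g_t$ is next to $f_{t+1}$ at $C_t$. At $Q_0$ the order is $(e_0,\alpha,r_0,r_1,\beta,f_0)$. The arms $e_0,r_0,\beta$ from $v_0$ alternate with the others, and they are opposite to $r_1,f_0,\alpha$ respectively.

\emph{Condition} (D3). Attach test disks by short branches to the right of $g_t$, to the left of $f_t$ ($t$ even), and to the left of $r_6$. Put the test disks of $e_1,\dots,e_5$ at their ends in $\Theta$. Put those of $\alpha,\pi,\kappa$ at the ends of their short wires. We check each vertex of rank $2$.
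\begin{itemize}
\item $K_o$ is a loop around the origin, and the test disks of the $g_t$ are outside it.
\item For even $t$, $K_{w_t}$ is a loop that does not enclose the origin. Its left side is formed by $r_t,f_t$ and its right side by $f_{t-1},g_t$. The test disks of $f_t$, $g_t$ and, for $t=6$, of $r_6$ are outside it.
\item For even $t$, $K_{w_{t+1}}$ is such a loop with left side $f_t$ and right side $r_{t+1},f_{t+1}$. The test disk of $f_t$ is outside it. For $t=0$, so is that of $\alpha$, which comes before the loop begins at $Q_0$.
\item For $t\neq1$, $K_{v_t}$ misses a ray in $\Theta$. This takes care of the test disks of the unit edges $e_s$ at $v_t$, and of $\pi$. The only unit edge at $v_1$ is $e_1$. Its test disk lies in $\Theta$ to the right of $r_1$, so it too can be joined to infinity.
\item It remains to consider $r_6$ at $v_0$. Between $\Theta$ and $r_6$, the set $K_{v_0}$ consists of arcs of $e_0$ and $e_5$, the disk $Q_5$, and the branch of $e_5$ that reaches $Q_5$ from the right. A path from the test disk can therefore run back along the left of $Q_5,r_5,\dots,r_1$ to $\Theta$ without meeting $K_{v_0}$.\qedhere
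\end{itemize}
\end{proof}

\subsection{Arithmetic up to sign}

An {\bf unsigned system} is a finite list of conditions, each on distinct variables, of the forms
\[
\mbox{(S)}\ X\pm Y\pm Z=0,\qquad\mbox{(M)}\ XY=\pm Z,\qquad\mbox{(U)}\ X=\pm1,\qquad\mbox{(T)}\ X\in3R.
\]
A solution in $R$ must satisfy each condition for some choice of its signs.

\begin{lemma}\label{lem:unsigned}
From $P$ one can compute an unsigned system such that a root of $P$ in $R$ gives a solution in $R$, and a solution in $\Z$ gives a root in $\Z$.
\end{lemma}

\begin{proof}
By adding variables, rewrite $P=0$ as a system of equations $x=0$, $x=1$, $x+y=z$ and $xy=z$. We express these through the three types
\begin{equation}\label{eq:types}
x+y+z=-1,\qquad z=x+y+3xy,\qquad x=0 .
\end{equation}
Below, $w$ is a new variable, and each $\mathbf 0$ is a new variable set equal to $0$.
\begin{itemize}
\item Replace $x+y=z$ by $x+y+w=-1$ and $z+\mathbf 0+w=-1$. Addition is now available.
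\item Replace $x=1$ by $\mathbf 0+\mathbf 0+w=-1$ and $x+w=\mathbf 0$.
\item Replace $xy=z$ by $w=x+y+3xy$ and $w=x+y+z+z+z$.
\item If a variable $x$ is repeated in an equation, use a copy $w=x+\mathbf 0+3x\mathbf 0$.
\end{itemize}
Solutions extend to the new system over any $R$, and over $\Z$ the two systems are equivalent.

For each variable $x$ introduce a variable $X$, and replace the three types in \eqref{eq:types} by (S), (M) and (U) respectively. For each $X$, also introduce $X_1$ and $X_3$ with the conditions
\[
X_1=\pm1,\qquad X_3\in3R,\qquad X\pm X_1\pm X_3=0 .
\]
A solution of \eqref{eq:types} in $R$ gives a solution with $X=1+3x$.

Conversely, in an integer solution each $X$ is prime to $3$. The conditions are unaffected by changing the sign of a variable, so we may assume that $X=1+3x$. Reducing mod $3$ now determines all signs, and the conditions become $X+Y+Z=0$, $XY=Z$ and $X=1$. These are equivalent to \eqref{eq:types}.
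\end{proof}

\subsection{Constructing a circuit from an unsigned system}

\begin{proposition}\label{prop:circuit}
From an unsigned system one can compute a spherical circuit $\Gamma$ with a drawing, such that a solution of the system in $R$ gives a complete solution of $\Gamma$ over $R$, and a weak solution of $\Gamma$ over $\Z$ gives a solution of the system in $\Z$.
\end{proposition}

\begin{proof}
New vertices have rank $1$ unless stated otherwise. The letters $a,b,c$ indicate levels $2,1,0$.

\medskip
\noindent{\bf Step 1:} The conditions.

For each condition of type (S), (M) or (T), take a separate circuit with one {\bf terminal} edge, from level $1$ to level $0$, for each of its variables.
\begin{itemize}
\item For (S), take a gate $(a,c)$ with middles $b_1,b_2,b_3$. The edges $a\to b_k$ are unit edges, and the edges $b_k\to c$ are the terminals.
\item For (M), take a gate $(a,c)$ with middles $b_1,b_2$ and a gate $(a,c')$ with middles $b_1,b_3$. The unit edges are $a\to b_2$, $a\to b_3$ and $b_1\to c'$. The terminals for $X,Y,Z$ are $b_3\to c'$, $b_1\to c$ and $b_2\to c$. The gate equations are $d_{a\to b_1}+X=0$ and $Yd_{a\to b_1}+Z=0$.
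\item For (T), take $\Gamma_3$ with terminal $y$.
\end{itemize}
The first two have drawings without double points, and the third is drawn by Proposition \ref{prop:draw}. Place these drawings in disjoint parts of the plane.

\medskip
\noindent{\bf Step 2:} The variables.

For each variable $X$ add an edge $a_X\to b_X$. It is a unit edge if $X$ is subject to (U). For each terminal $b\to c$ belonging to $X$, add:
\begin{itemize}
\item edges $a_X\to b$ and $b_X\to c$, and the gate $(a_X,c)$;
\item new vertices $b^\circ,c^\circ$, unit edges $a_X\to b^\circ\to c^\circ$, an edge $b\to c^\circ$, and the gate $(a_X,c^\circ)$;
\item new vertices $a^*,b^*$, unit edges $a^*\to b^*\to c$, an edge $a^*\to b_X$, and the gate $(a^*,c)$.
\end{itemize}
Since the variables in each condition are distinct, each new gate has exactly two middles. The old gates acquire no new middles.

In a weak solution over $\Z$, the last two gates force $d_{a_X\to b}$ and $d_{b_X\to c}$ to be $\pm1$. The first gate then gives $d_{b\to c}=\pm d_{a_X\to b_X}$. By Step 1 and Proposition \ref{prop:three}(1), the numbers $d_{a_X\to b_X}$ solve the unsigned system.

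Conversely, take a solution of the system in $R$, normalized so that $X=1$ in each condition (U). Put $d_{a_X\to b_X}=X$. Give each terminal the value $\eta X$, with signs $\eta=\pm1$ chosen so that the circuits of Step 1 have solutions; for (T) use Proposition \ref{prop:three}(2). The new gate equations hold with
\[
d_{a_X\to b}=1,\qquad d_{b_X\to c}=-\eta,\qquad d_{b\to c^\circ}=-1,\qquad d_{a^*\to b_X}=\eta .
\]

To extend the drawing, place the three new gates and their test disks near the free end of the terminal wire, joined in a tree without double points. The wires of the other edges at $a_X$ and $b_X$, together with all disks, do not separate the plane. Draw the wire of $a_X\to b_X$ as a generic tree in their complement. It is compatible with every edge $i\to j$ that it crosses. [Otherwise $i\to b_X$ is an edge, so $i=a^*$ and $j=b^*$. But $a_X\to b^*$ is not an edge.]

\medskip
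\noindent{\bf Step 3:} Making the circuit spherical.

The sheet graph is now a forest, and each of its components contains a vertex $i$ of rank $1$. Add one vertex $a_\infty$ of level $2$. For each component, join $a_\infty$ to $i$ by a unit edge if $\mu(i)=1$. Otherwise join both of them by unit edges to a new vertex of level $1$. The sheet graph becomes a tree, and no gate acquires a middle.

\medskip
\noindent{\bf Step 4:} Completing the solutions.

Consider each pair $(a,c)$ that has a middle but is not a gate. Add a vertex $b_{ac}$ of the same rank as $a$, a unit edge $a\to b_{ac}$, and an edge $b_{ac}\to c$. The new vertex is a middle only of $(a,c)$, and the sheet graph is still a tree. Any solution extends to a complete one, by solving \eqref{eq:gate} for $d_{b_{ac}\to c}$.

The edges added in Steps 3 and 4 are not arms of any gate. We draw their wires and test disks far from everything else, which preserves (D3).
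\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Lemma \ref{lem:unsigned} and Proposition \ref{prop:circuit} to $P$, and put $L_P=L(\Gamma)$. This is a sphere. The drawing and the heights can be chosen piecewise linear with rational data and then smoothed. So the front, encoded by a triangulation of its base projection and the order and incidence of the sheets above each simplex, is computable from $P$.

A root in $R$ gives a complete solution over $R$, and hence an augmentation by Proposition \ref{prop:aug}. This proves the statement about rings and (1)$\Rightarrow$(4). Proposition \ref{prop:gf} gives (1)$\Rightarrow$(2), and (2)$\Rightarrow$(3) holds by definition.

Either (3) or (4) gives a window system over $\Z$ by Proposition \ref{prop:window}. Proposition \ref{prop:weak} then gives a weak solution, and so an integer root of $P$.

For a general surface $M$, extend the family of Proposition \ref{prop:gf} by $\tau$. The remaining arguments take place above the disk.
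\end{proof}

\section{A converse over the integers}\label{sec:converse}

Let $\Sph$ be the sphere spectrum. We use the following two results.

\begin{enumerate}
\item[(A)] (Courte--Shende \cite{CS}, main theorem.) A fiberwise tame generating family for a closed Legendrian $L$ determines a simple sheaf of spectra on $M\times\R$ with singular support $L$, vanishing for $z\ll0$. Conversely, such a sheaf determines a null-homotopy of the composite
\[
L\to U/O\simeq B(\Z\times BO)\to B(\Z\times BG)
\]
of the stable Gauss map with the delooped $J$-homomorphism. The sheaf comes from a fiberwise tame generating family if this null-homotopy lifts to $U/O$.
\item[(B)] (Li \cite[Section 1.2]{Li}.) Let $L\subset J^1\R^2$ be closed with non-degenerate Reeb chords. If $\mathcal G$ is a compactly supported sheaf of microlocal rank one over a field, with singular support $L$, then $\dim\Ext^j(\mathcal G,\mathcal G)$ is at most the number of Reeb chords of LCH degree $2-j$.
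\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:converse}]
Given a generating family, tensor the sheaf from (A) with $\Z$. The result vanishes on the unbounded component of the complement of the front, so it has compact support.

Conversely, let $\FF$ be a sheaf over $\Z$ as in the statement. Sheaves and generating families persist under Legendrian isotopy \cite{GKS,CS}. After a small isotopy we may therefore assume that $L$ is real analytic \cite{CE}. Then $\FF$ is constructible for a finite subanalytic triangulation of $S^3\supset\R^2\times\R$, and we view it as a diagram of perfect complexes indexed by the simplices.

We lift this diagram through the Postnikov truncations $\Sph_k$ of $\Sph$, starting from $\Sph_0=\Z$. The map $\Sph_k\to\Sph_{k-1}$ is a square-zero extension by $(\pi_k\Sph)[k]$; see \cite[Section 7.4.1]{Lu1}. The obstruction to the $k$-th lift thus lies in
\[
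\Ext^{k+2}_\Z(\FF,\FF\otimes^{\mathbf L}\pi_k\Sph);
\]
see \cite[Theorem 16.2.0.2]{Lu2} for the gluing of modules used here. For $k\geq1$ the group $\pi_k\Sph$ is finite. By a composition series, it suffices to show for each prime $p$ that
\[
\Ext^{k+2}_\Z(\FF,\FF/p)=\Ext^{k+2}_{\Z/p}(\FF/p,\FF/p)
\]
vanishes, where $\FF/p=\FF\otimes^{\mathbf L}\Z/p$. This follows from (B), since there are no chords of degree $-k$.

In the limit we obtain a constructible sheaf $\widetilde\FF$ of bounded below spectra with $\widetilde\FF\otimes\Z\simeq\FF$. Its stalks and microlocal stalks are finite limits of the terms of the diagram. They are therefore bounded below, and their homology is that of the corresponding stalks of $\FF$. By the Hurewicz theorem, a bounded below spectrum is zero if its homology vanishes, and is a sphere if its total homology is $\Z$. Hence $\widetilde\FF$ is simple and compactly supported, with singular support $L$.

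Finally, the fiber of $B(\Z\times BO)\to B(\Z\times BG)$ is $B(G/O)$, which is $2$-connected. Since $L$ is a surface, the null-homotopy in (A) lifts.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{A sphere for the equation $3x=1$}

A single copy of $\Gamma_3$ already answers the questions from \cite{RS2}. Declare $y$ to be a unit edge, with a test disk at the end of its wire. This joins the two trees of the sheet graph. The resulting Legendrian $L_{1/3}$ is a sphere with at most $106$ sheets above any point.

\begin{proposition}
The sphere $L_{1/3}$ has no tame at infinity generating family. Its simplicial DGA has a $0$-graded augmentation to a field if and only if the characteristic of the field is not $3$.
\end{proposition}

\begin{proof}
By Propositions \ref{prop:weak} and \ref{prop:three}(1), a window system over $R$ forces $3R$ to contain a unit. With Proposition \ref{prop:window}, this rules out generating families and augmentations in characteristic $3$. If $3$ is invertible, apply Proposition \ref{prop:three}(2) with $x=1/3$, followed by Proposition \ref{prop:aug}.
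\end{proof}

The number of augmentations of this DGA to $\mathbb F_q$ thus vanishes for infinitely many $q$, but not for all. Rutherford and Sullivan ask in \cite{RS4} whether the augmentation numbers of a Legendrian surface are given by a rational function of $q^{1/2}$. If the simplicial DGA computes the LCH DGA over $\Z$, which we have not proved, then $L_{1/3}$ shows that the answer is no.

\subsection{Spheres with augmentations to every field}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The polynomial $P_0(u)=(2u-1)(3u-1)$ has no integer root. It has a root in every field and modulo every prime power, and hence in every $\Z/m$. By Theorem \ref{thm:main}, $L_{P_0}$ satisfies (1); the MC2F is provided by \cite[Theorem 1.1]{RS2}.

For any $P(x_1,\dots,x_n)$, the product $P_0(u)P(x_1,\dots,x_n)$ has roots in all of these rings. It has an integer root exactly when $P$ does. An algorithm as in (2), applied to the spheres $L_{P_0P}$, would therefore decide whether $P$ has an integer root. By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Ma}, no such algorithm exists.
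\end{proof}

\end{document}
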